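# Ivrii's conjecture and the two-term Weyl law for planar domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the periodic orbits of every planar billiard with piecewise $C^\infty$ boundary have measure zero. Consequently, Weyl's two-term eigenvalue asymptotics holds for every bounded smooth planar domain. The proof passes to Taylor series along an orbit. Algebraic mirrors are handled by the Galois theory of the billiard correspondence, and transcendental mirrors by a theorem of Ax–Schanuel type for planar webs.

## 1. Introduction

Ivrii [Iv] proved Weyl's two-term law for smooth domains whose periodic billiard orbits have measure zero. He conjectured that this hypothesis always holds. In the plane, the best previous results are the following.

- The conjecture holds for period 3 (Rychlik [Ry], Stojanov [St]) and period 4 (Glutsyuk–Kudryashov [GK]).
- It holds for polygons, convex analytic domains and concave piecewise analytic domains (see Safarov–Vassiliev [SV]), and for generic smooth domains (Petkov–Stojanov [PS]).
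- It holds for odd periods when the mirrors are algebraic and avoid the circular points (Glutsyuk [G1]).
- It holds for algebraic tables with algebraically independent coefficients. Weinreich [W2] proved this using the algebraic billiards of [W1].

The general problem is listed as open in [Kr]. Callis [Ca] constructed periodic orbits whose return maps agree with the identity to any prescribed finite order. We show that infinite order is impossible.

**Theorem 1.** *Let a ray in $\mathbb R^2$ undergo $k\ge1$ transversal reflections in $C^\infty$ arcs, consecutive reflection points being distinct. Let $T$ be the germ of the map from incoming to outgoing oriented lines. Then $T$ does not agree with the identity to infinite order at the ray.*

**Corollary.**

1. *(Ivrii's conjecture.) The periodic orbits of a planar billiard with piecewise $C^\infty$ boundary have measure zero. Moreover, no orbit is absolutely periodic, as conjectured in [SV].*
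2. *(Weyl's conjecture.) For every bounded $U\subset\mathbb R^2$ with $C^\infty$ boundary, the Dirichlet $(-)$ and Neumann $(+)$ eigenvalues satisfy*
$$\#\{j:\lambda_j\le\lambda\}=\frac{|U|}{4\pi}\lambda\mp\frac{|\partial U|}{4\pi}\sqrt\lambda+o(\sqrt\lambda).$$
3. *(Plakhov's invisibility conjecture [Pl], in the plane.) In a system of $C^\infty$ mirrors, the rays that are reflected a finite positive number of times and leave along their original oriented line have measure zero.*

*Proof.* A smooth function that vanishes on a set vanishes to infinite order at each Lebesgue density point of that set. This gives (1) and (3). Statement (2) follows from (1) and [Iv]. ∎

We make no claim in higher dimensions.

Sections 3 and 4 treat algebraic mirrors. They extend to all iterates the monodromy argument of [W1] for the irreducibility of the billiard correspondence. The passage from short words to long ones is in the spirit of Burger–Mozes [BMo]. Sections 5 and 6 treat transcendental mirrors, using Kähler differentials as in Ax [Ax] and a Goursat-type argument (compare [BCFN]). The one deep billiard result used for Theorem 1 is the solution of the polynomial Birkhoff conjecture, stated in Section 3.

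## 2. Formal trajectories

Choose local coordinates $s_1,s_2$ on the space of lines, centred at the given ray. Replace the reflection points $x_1,\dots,x_k$, the unit velocities $q_0,\dots,q_k$ and the lines $\ell_0,\dots,\ell_k$ by their Taylor series. We call these data a *trajectory*. Parts of trajectories and reversed trajectories are trajectories.

Lines are unoriented unless stated otherwise. Transversal reflection is a local diffeomorphism. So each $\ell_j$ is a formal coordinate system, and in particular a generic point of the dual plane.

The $j$th mirror is *transcendental* if the two coordinates of $x_j$ are algebraically independent over $\mathbb C$. Otherwise it is *algebraic*, and $x_j$ is a generic point of an irreducible curve. Since algebraic power series converge, this curve is the Zariski closure of a real analytic arc. We call such curves *real*.

A mirror is *flat* if its curve is a line. A flat mirror can be removed by *unfolding*, that is, by reflecting the rest of the trajectory in it.

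**Theorem 2.** *If some mirror of a trajectory is not flat, then $\ell_k$ is not defined over the field $\mathbb C(\ell_0)$.*

*Theorem 2 implies Theorem 1.* Suppose $\ell_k=\ell_0$. Then all mirrors are flat. The product of the corresponding reflections fixes a generic line, so it is the identity, and $k\geq 2$. Put $l_j=|x_{j+1}-x_j|$. Unfolding gives $x_k-x_1=(\sum l_j)q_0$, whereas $x_k-x_1=\sum l_jq_j$. At $s=0$ this forces $q_1=q_0$, contrary to transversality. ∎

Unfolding changes $\ell_k$ by a fixed isometry. **From now on we assume that no mirror is flat.**

## 3. Three lemmas on algebraic mirrors

Write lines as $\xi_0+\xi_1X+\xi_2Y=0$, and put $N=\xi_1^2+\xi_2^2$. If $P(\xi)$ is a form of even degree, then $P(\ell)$ is well defined modulo squares. We write $a\equiv b$ in a field if $ab$ is a nonzero square there.

Let $C$ be a real curve of degree $d\ge2$, with dual curve $C^*$. For generic $x\in C$, the reflection $r_x$ acts on the coordinate vectors of lines through $x$ as a linear involution preserving $N$.

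**Theorem (Bialy–Mironov [BMi], Glutsyuk [G2]).** *Let $\Psi$ be a form of degree $2n$ that is not a constant multiple of $N^n$. If $\Psi\circ r_x=\Psi$ on the lines through a generic $x\in C$, then $C$ is a conic.*

This is [G2, Theorem 1.25], applied to $C^*$ and the function $\Psi/N^n$.

A generic line $\ell$ meets $C$ in points $x^1,\dots,x^d$. They generate a Galois extension $S/\mathbb C(\ell)$ with group $\mathfrak S_d$ [ACGH, III.1]. Its quadratic subfield is generated by $\sqrt{P_C(\ell)}$, where $P_C$ is a reduced form of even degree. This form is the equation of $C^*$ times the equations of some pencils through singular points of $C$. The cycle type of inertia along such a pencil is given by the multiplicities of the branches at the point.

**Lemma 3.1.** *Let $d\ge3$. Let $P$ be a reduced form of even degree with a nonlinear irreducible factor, and put $\chi_a=P(r_{x^a}\ell)$.*

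(i) *$\chi_1\chi_2$ is not a square in $\mathbb C(x^1,x^2)$.*

(ii) *If $\chi_1\chi_2$ is a square in $S$, then $d=4$, $P\ne P_C$, and $\chi_1\chi_2\equiv P_C(\ell)$ in $\mathbb C(x^1,x^2)$.*

*Proof.* Let $\Gamma=\{(x,\ell):x\in C\cap\ell\}$, with the birational involution $r$ given by reflection. Call an irreducible curve in $\Gamma$ *ordinary* if it dominates $C$ and is not the curve of pairs $(x,T_xC)$. The involution $r$ permutes the ordinary curves. The projection to the dual plane is étale at their generic points. Hence $P\circ r$ has order $0$ or $1$ along an ordinary curve. Call the curve *marked* if the order is $1$.

Suppose $(x^1,\ell)$ and $(x^2,\ell)$ are distinct generic points of ordinary curves. The map from $C\times C$ to the dual plane is étale at $(x^1,x^2)$. So $\chi_1\chi_2$ has odd order there exactly when the two markings differ.

(i) If $\chi_1\chi_2$ is a square, the marking of an ordinary curve depends only on its image in the dual plane. Let $Q$ be the reduced equation of the images of the marked curves. On the pencil through a generic $x\in C$, the forms $P\circ r_x$ and $Q$ have the same zeros away from $T_xC$. Thus
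$$P\circ r_x=c\,t^eQ,$$
where $c=c(x)$, $e\in\mathbb Z$, and $t$ is a linear form vanishing at $T_xC$. Since $t\circ r_x=\pm t$, we also have $P=\pm c\,t^e\,Q\circ r_x$. Hence $(PQ)^2$ is invariant under $r_x$. By the theorem above $C$ is a conic, a contradiction.

(ii) We have $\mathrm{Gal}(S/\mathbb C(x^1,x^2))=\mathfrak S_{d-2}$. So (i) gives $d\ge4$ and $\chi_1\chi_2\equiv P_C(\ell)$. Therefore any two of the $d-2$ residual intersection points of a generic tangent have different markings. This forces $d=4$. It also shows that the two residual points are separately rational functions of the point of tangency $y$. They define ordinary curves $W_1$ (marked) and $W_2$ (unmarked).

We claim that $P_C$ has no linear factor. For a pencil through a double point, the two moving intersection points lie on one ordinary curve. Their markings agree, so this pencil does not divide $P_C$.

If the pencil through a triple point divides $P_C$, the branches there have multiplicities $2$ and $1$. Then $C$ is projectively equivalent to $(y^2:y^3:y^4+g_1y+g_0)$ with $g_0\ne0$. By Vieta's formulas, the parameters of the two residual points have squared difference
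$$\big((g_1y+2g_0)^2-4g_0y^4\big)/y^6.$$
This is not a square in $\mathbb C(y)$: compare the coefficients of $y^3$, $y$ and $y^2$ in the numerator. The claim follows.

Now suppose $P=P_C$. Then $r(W_1)$ is $W_1$ or $W_2$. The second case would make $W_2$ marked, so $r(W_1)=W_1$. Write $W_1=\{(\varphi(y),T_yC)\}$. Then $r$ induces an automorphism $\iota$ of the normalization of $C$ with $\varphi\iota=\varphi$.

Let $\theta$ be the tangent angle, so that $\tau=e^{2i\theta}$ is a nonconstant rational function on $C$. The reflection law gives $\tau\cdot(\tau\circ\iota)=(\tau\circ\varphi)^2$. Comparing degrees, $\deg\varphi=1$, so $\iota$ is the identity. Thus $T_yC$ is the normal at $\varphi(y)$. In particular $\tau\circ\varphi=-\tau$, so $\varphi$ has finite order.

Passing from tangents to normals replaces the support function $h(\theta)$ by $h'(\theta)$. Hence $h^{(n)}=h$ for some $n>0$. Since $h$ is algebraic over $\mathbb C(e^{i\theta})$, it is a combination of $e^{\pm i\theta}$. Then all tangents of $C$ are concurrent, which is absurd. ∎

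**Lemma 3.2.** *If $d=3$ and $\psi_a=P_C(r_{x^a}\ell)$, then $\psi_1\psi_2\psi_3$ is not a square in $S$.*

*Proof.* Take a generic tangent to $C$, let $x^1$ be its residual point, and let $\ell$ be its reflection at $x^1$. It suffices to show that $\ell$, $r_{x^2}\ell$ and $r_{x^3}\ell$ each meet $C$ in three distinct points. For then, along this curve of lines $\ell$, the extension $S$ is unramified and $\psi_1,\psi_2,\psi_3$ have orders $1,0,0$.

An irreducible cubic has $9$, $3$ or $1$ smooth flexes, so $C$ has a real one. Either it is finite, or it is at infinity with a finite asymptote, or its tangent is the line at infinity. In suitable Euclidean coordinates, and up to nonzero coefficients, a local parametrization then has leading terms
$$(a,a^3),\qquad(a^{-1},a^2),\qquad(a^{-3},a^{-2}),$$
respectively. Replace $a$ by $\varepsilon a$, rescale the two axes, and let $\varepsilon\to0$. The curve tends to the displayed model cubic. Before rescaling, the slopes involved are $O(\varepsilon^n)$ with $n=2,3,1$. So in the limit, the incoming and outgoing slopes add up to twice the slope of the tangent. It is enough to check the assertion in these models.

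In each model, three points are collinear when their parameters sum to zero. If $e_2,e_3$ are the elementary symmetric functions of the parameters, the line has slope $-e_2$, $e_3$, $e_3/e_2$, respectively. The tangent at $1$ has residual point $-2$. Its reflection $\ell$ there has slope $21$, $34$, $-10/3$. The other two points of $\ell$ are $b=1\pm3\sqrt2$ in the first two models and $b=1\pm3i$ in the third.

Thus $\ell$ is transversal, and $r_b\ell$ is not tangent at $b$. If it were tangent at $-b/2$, homogeneity would give $(-b/2)^n=1$, which is false. Nor does it pass through the cusp of the model. That would require infinite slope in the first two models, and $b=-10$ in the third. ∎

A *confocal family* consists of the conics with dual forms $I-\lambda N$, for a fixed $I$. A *block* is a trajectory whose mirrors lie in one confocal family. Let $P_i=I-\lambda_iN$, $1\le i\le\rho$, be the dual forms of its distinct mirrors. Let $\ell,\ell'$ be its first and last lines. Every reflection in the block preserves $I$ and $N$ [Ta, Ch. 4]. So $\ell$ and the reflection points generate the field
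$$L=\mathbb C(\ell)\big(\sqrt{P_1(\ell)},\dots,\sqrt{P_\rho(\ell)}\big),\qquad G:=\mathrm{Gal}(L/\mathbb C(\ell))=(\mathbb Z/2)^\rho.$$

**Lemma 3.3.** *Let $P$ be a reduced form of even degree with a nonlinear irreducible factor outside the pencil spanned by $I$ and $N$. Fix a second, different confocal family. Then for some $g\in G$ there is no congruence*
$$P(\ell')P(g\ell')\equiv R_g(\ell)\quad\text{in }L\tag{1}$$
*in which $R_g$ is a product, possibly empty, of dual forms of distinct smooth conics of the second family.*

*Proof.* **Translations.** Let $F^+=\mathbb C(\ell)(\sqrt{N(\ell)})$ be the field of oriented lines. Put $\lambda=I/N$ and $\Bbbk=\overline{\mathbb C(\lambda)}$. The forms $N,P_1,\dots,P_\rho$ are independent modulo squares. So $G$ acts on $F^+L=F^+(\sqrt{\lambda-\lambda_i})_i$ by all sign changes.

For the line $X\cos\theta+Y\sin\theta=p$, we may take $\lambda=p^2-c^2\cos^2\theta$ for ellipses and hyperbolas, $\lambda=p\cos\theta$ for parabolas, and $\lambda=p^2$ for circles. The field $\Bbbk F^+$ is the function field of a curve $\mathcal C$ over $\Bbbk$. In the first case $\mathcal C$ has genus one and the differential $dp\wedge d\theta/d\lambda$ is regular. In the other cases $\mathcal C$ is rational and this differential has two simple poles, which we delete.

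Reflections preserve this differential, so they act on $\mathcal C$ by translations. The two reflections in the $i$th conic are translations by $\pm t_i$, exchanged by the sign of $\sqrt{\lambda-\lambda_i}$. Each $t_i$ has infinite order, since it is nonzero and tends to zero as $\lambda\to\lambda_i$. Thus $\ell'=\ell+t$, where $t=\sum n_it_i$.

**Some $n_i$ is nonzero.** Otherwise the first and last oriented lines of the block coincide. Consider
$$\Lambda=\sum_j\langle x_{j+1}-x_j,\;q_j-q_0\rangle,$$
summed over the interior segments of the block. The identities $\langle dx_j,q_j-q_{j-1}\rangle=0$ and $\langle q_j,dq_j\rangle=0$ give $d\Lambda=0$. Evaluating at $s=0$ shows that the constant $\Lambda$ is positive. But the involution of $F^+L$ over $L$ fixes every $x_j$ and negates every $q_j$. So $\Lambda=-\Lambda$, a contradiction. We may assume $n_1\ne0$.

Let $g$ change only the sign of $t_1$, and suppose (1) holds. Let $Z,Z_g\subset\mathcal C(\Bbbk)$ be the finite sets where $P$ and $R_g$ have odd order. Points of $\mathcal C$ over base points of the pencil do not contribute, because the orientation cover ramifies there. All other zeros are simple, and are generic points of components on which $\lambda$ is nonconstant. So $Z\ne\emptyset$, and (1) gives the symmetric difference
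$$Z_g=(Z-t)\,\triangle\,(Z-gt).$$
This set is nonempty, since $2n_1t_1$ has infinite order.

If another coefficient $n_2$ is nonzero, apply an automorphism of $\Bbbk F^+/F^+$ that changes the sign of $t_2$ and of no other $t_i$. It preserves $Z$ and $Z_g$. Hence $Z_g=Z_g+2n_2t_2$, which is impossible.

So $t=n_1t_1$. Then $Z_g$ meets each orbit of $2t$ in an even number of points. It therefore contains two points differing by $Mt_1$ with $M\ge2$.

**A degree argument.** We have obtained successive reflection points $a_0,\dots,a_{M+1}\in\mathbb P^1(\Bbbk)$ on the first conic. The first and last chords are generic tangents to smooth conics. View the $a_j$ as functions on a compact Riemann surface on which $\lambda$ is nonconstant.

The chords tangent to a smooth conic form a curve of bidegree $(2,2)$ in $\mathbb P^1\times\mathbb P^1$ containing no fibre. Its components have bidegree $(2,2)$ or $(1,1)$. Hence
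$$\deg a_0=\deg a_1,\qquad\deg a_M=\deg a_{M+1}.\tag{2}$$

The points $a_{j\pm1}$ are the roots in $b$ of $(I-\lambda N)(a_j,b)$. A noncircular ellipse or a hyperbola contains none of its complex foci and no circular point. So for such a conic, this quadratic is nonzero for every $(a_j,\lambda)\in\mathbb P^1\times\mathbb P^1$. It follows that
$$\deg a_{j-1}+\deg a_{j+1}=2\deg a_j+\deg\lambda.$$
This strict convexity contradicts (2).

For the parabola $(a^2-1,2a)$ and the circle $a=X+iY$, the quadratics are, respectively,
$$b^2-\kappa a_jb+a_j^2+2-\kappa\qquad\text{and}\qquad b^2-\kappa a_jb+a_j^2,$$
where $\kappa$ is a Möbius function of $\lambda$. At a point of the Riemann surface, let $o_j\ge0$ be the pole order of $a_j$ for the parabola, and $|\operatorname{ord}a_j|$ for the circle. We claim that $o_j$ is convex in $j$, and nonconstant at a pole of $\kappa$.

For the circle, $\operatorname{ord}a_j$ is an arithmetic progression, and it is nonconstant at a pole of $\kappa$. For the parabola, $o_{j-1}+o_{j+1}$ is the largest pole order of the coefficients, which is at least $2o_j$. At a pole of $\kappa$, either $o_1=0<o_0+o_2$, or $a_0+a_2=\kappa a_1$ has a larger pole than $a_1$. This proves the claim.

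Summing over all points and using (2), we see that each sequence $o_j$ is affine and that the slopes sum to zero. So some slope is negative. Since $o_3\ge0$, at that point $1<o_0/o_1\le3/2$. But on a curve of bidegree at most $(2,2)$, a ratio of positive orders is $\frac12$, $1$ or $2$. This is a contradiction. ∎

## 4. Algebraic trajectories

Suppose all mirrors are algebraic. Divide the trajectory into *steps*. A step is either a maximal block or one reflection in a curve of degree at least $3$. We call the result a *chain*.

Renumber so that step $j$ leads from $\ell_{j-1}$ to $\ell_j$. Let $K[i,j]$ be the field generated by $\ell_i$ and the reflection points of steps $i+1,\dots,j$. It contains the coordinates of $\ell_i,\dots,\ell_j$ and is unchanged by reversing the chain.

We attach to step $j$ a Galois extension $S_j/F_j$, with group $G_j$, and a set of *discriminants*.

- For a block, $F_j=\mathbb C(\ell_{j-1})$ and $S_j=K[j-1,j]$. The discriminants are the nonempty products of distinct $P_i$.
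- A step at a point $x_j$ of a curve $C$ is *repeated* if step $j-1$ is also on $C$. Its *alternatives* are the points of $\ell_{j-1}\cap C$, omitting $x_{j-1}$ if the step is repeated. Let $e_j$ be their number. Put $F_j=K[j-2,j-1]$ if the step is repeated, and $F_j=\mathbb C(\ell_{j-1})$ otherwise. The alternatives generate $S_j$, and $G_j=\mathfrak S_{e_j}$. The only discriminant is $P_C$.

In both cases, the quadratic subfields of $S_j/F_j$ are generated by $\sqrt{P(\ell_{j-1})}$ with $P$ a discriminant. Every nontrivial quotient of $G_j$ has a quotient of order two.

A form $P$ is *admissible* for a chain in either of two cases. It may be $P_C$ for a real curve $C$ of degree at least $3$. Or it may be a nonempty product of distinct dual forms of real conics in one confocal family, provided this is not the family of the last step.

For a chain of $n$ steps, we say that $P(\ell_n)$ *descends to* a subfield of $K[0,n]$ if it is congruent in $K[0,n]$ to an element of that subfield.

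**Proposition 4.1.** *For every chain of $n\ge1$ steps and every admissible $P$, the following hold.*

(A) *$\mathrm{Gal}(S_nK[0,n-1]/K[0,n-1])=G_n$.*

(B) *$P(\ell_n)$ does not descend to $K[0,n-1]$, except possibly when step $n$ is repeated on a curve $C$ and either*

&emsp;(a) *$C$ is a quartic and $P\ne P_C$, or*

&emsp;(b) *$C$ is a cubic and step $n-2$ is a block.*

*In these exceptional cases, $P(\ell_n)$ does not descend to $K[0,n-2]$.*

*Proof.* We use induction on $n$, for all chains at once. We first record two consequences.

The extension $K[i-1,j]/K[i,j]$ is the last step of a reversed chain. Once (A) is known for that chain, the extension has one of two types.

- *Type I:* it is Galois, with an elementary abelian $2$-group.
- *Type II:* it has no intermediate field, and its Galois closure has group $\mathfrak S_e$, where $e\ge3$ is its degree.

In both types, the quadratic subfields of the Galois closure come from $P'(\ell_i)$, where $P'$ is a discriminant of step $i$.

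Next, let $P',P''$ be discriminants of steps $i<j\le n$. Unless $j=i+1$ and step $j$ is repeated,
$$P'(\ell_i)\not\equiv P''(\ell_{j-1})\quad\text{in }K[i,j-1].\tag{3}$$
For $j=i+1$, the two forms have different nonlinear factors. For $j>i+1$, apply (B) to steps $i+1,\dots,j-1$.

**Proof of (A).** Enlarge the base field from $F_n$ to $K[0,n-1]$, one step at a time. Suppose the Galois group first shrinks between $K[i,n-1]$ and $K[i-1,n-1]$. Then $S_nK[i,n-1]$ meets the Galois closure of this step in a nontrivial Galois extension. That extension has a quadratic subfield, contradicting (3).

**Claim.** *Let $j\le n$ and $e_j\ge3$. Let $M/F_j$ be a finite Galois extension containing $S_j$, with $\mathrm{Gal}(M/S_j)$ a $2$-group. Let $O(M)$ be the normal subgroup of $\mathrm{Gal}(M/F_j)$ generated by the elements of odd order. For any $a\in K[0,j-1]$, every element of $O(M)$ extends to an automorphism fixing $K[0,j-1](\sqrt a)$.*

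Again enlarge the base one step at a time, and let $H_i=\mathrm{Gal}(MK[i,j-1]/K[i,j-1])$. An extension of type I replaces $H_i$ by a normal subgroup of $2$-power index, which retains all elements of odd order. The same holds for adjoining $\sqrt a$.

Suppose an extension of type II shrinks $H_i$. Then it lies in $MK[i,j-1]$, so $H_i$ maps onto its group $\mathfrak S_e$. By (A), $H_i$ also maps onto $G_j$, with kernel a $2$-group. A normal $2$-subgroup of $\mathfrak S_e$, $e\geq3$, consists of even permutations. So the two sign characters of $H_i$ coincide, contradicting (3). This proves the claim.

**Proof of (B), Case 1: $e_n\ge3$.** Label the alternatives $x^1=x_n,x^2,\dots$, and put $\chi_a=P(r_{x^a}\ell_{n-1})$. Let $M$ be obtained from $S_n$ by adjoining all $\sqrt{\chi_a}$.

Suppose $\chi_1\chi_2$ is not a square in $S_n$. Choose $v\in\mathrm{Gal}(M/S_n)$ that negates exactly one of $\sqrt{\chi_1},\sqrt{\chi_2}$. Choose $g$ of odd order inducing a $3$-cycle that sends $x^2$ to $x^1$. Then
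$$(vgv^{-1})g^{-1}\in O(M)\ \text{ fixes }S_n\text{ and negates }\sqrt{\chi_1}.\tag{4}$$
By the claim, $\chi_1=P(\ell_n)$ does not descend to $K[0,n-1]$.

Otherwise Lemma 3.1(ii) applies, so $C$ is a quartic and $P\ne P_C$. Suppose first that step $n$ is not repeated and that $\chi_1\equiv a\in K[0,n-1]$. By (A), also $\chi_2\equiv a$ in $K[0,n-1](x^2)$. So $P_C(\ell_{n-1})$ is a square in $K[0,n-1](x^1,x^2)$, contradicting (A).

If step $n$ is repeated, we are in case (a). Lemma 3.1(ii), for the pair $x_{n-1},x_n$, gives
$$P(\ell_n)\equiv P(\ell_{n-2})\,P_C(\ell_{n-1})\quad\text{in }K[0,n].$$
If $P(\ell_n)$ descended to $K[0,n-2]$, then $P_C(\ell_{n-1})$ would be congruent to an element of $K[0,n-2]$. Since $[K[0,n]:K[0,n-1]]=3$, this congruence would already hold in $K[0,n-1]$. That contradicts (B) for the first $n-1$ steps.

**Case 2: step $n$ is a block.** Suppose $P(\ell_n)$ descends to $K[0,n-1]$. By (A), for each $g\in G_n$ the element $\nu=P(\ell_n)P(g\ell_n)$ of $K[n-1,n]$ is a square in $K[0,n]$.

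If $\nu$ is not a square in $K[n-1,n]$, it first becomes one in some extension $K[i-1,n]/K[i,n]$. This extension has type I, and $\nu\equiv P'(\ell_i)$ in $K[i,n]$ for a discriminant $P'$ of step $i$.

If $i\le n-2$, consider the reversed chain of steps $n,\dots,i+1$. For it, $P'(\ell_i)$ descends to the field of the first step. This contradicts (B), since an exceptional chain beginning with a block has at least three steps. So $i=n-1$, and step $n-1$ is a block, necessarily of another family. Thus (1) holds for every $g$, contradicting Lemma 3.3.

**Case 3: step $n$ is repeated on a cubic $C$.** Write $\ell_{n-1}\cap C=\{x^1,x^2,x^3\}$ with $x^1=x_{n-1}$ and $x^2=x_n$. Put $\chi_a=P(r_{x^a}\ell_{n-1})$. By Lemma 3.1(i), $\chi_2\chi_3$ is not a square in $S_n=K[n-2,n]$.

Assume first that (b) holds, so that $e_{n-1}=3$. Let $M$ be the Galois closure of $S_{n-1}(x_n,\sqrt{\chi_2})$ over $F_{n-1}$. Its group over $S_{n-1}$ is a $2$-group. Apply (4) to step $n-1$ and the form $P_C$. Since elements of odd order lift to elements of odd order, we obtain $g\in O(M)$ that fixes $S_{n-1}$ and negates $\sqrt{P_C(\ell_{n-1})}$. Thus $g$ exchanges $x^2$ and $x^3$.

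Choose $h\in\mathrm{Gal}(M/S_n)$ that negates exactly one of $\sqrt{\chi_2},\sqrt{\chi_3}$. The commutator of $g$ and $h$ lies in $O(M)$, fixes $x_{n-1}$ and $x_n$, and negates $\sqrt{\chi_2}$. By the claim, $\chi_2=P(\ell_n)$ does not descend to $K[0,n-2]$.

Now assume that (b) fails and that $\chi_2$ descends to $K[0,n-1]$. By (A), $\chi_2\chi_3$ is a square in $K[0,n]$. As in Case 2, $\chi_2\chi_3\equiv P'(\ell_i)$ in $K[i,n]$, where $i\le n-2$ and $K[i-1,n]/K[i,n]$ has type I.

If $i\le n-3$, then for the reversed chain $P'(\ell_i)$ descends to the field of the first two steps. This contradicts (B), since a chain of three steps beginning with two steps on the same cubic is not exceptional. So $i=n-2$.

Step $n-2$ is not a block and has type I, so it is on $C$. In the notation of Lemma 3.2, we get $\chi_2\chi_3\equiv\psi_1$ in $S_n$. Multiplying the three conjugates of this relation gives $\psi_1\psi_2\psi_3\equiv1$, a contradiction. ∎

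**Corollary 4.2.** *Theorem 2 holds when all mirrors are algebraic.*

*Proof.* Choose any admissible $P$. If $\ell_n$ were defined over $\mathbb C(\ell_0)=K[0,0]$, then $P(\ell_n)$ would descend to that field, contradicting (B). ∎

## 5. An Ax–Schanuel theorem for webs

Let $\mathbb K$ be a differential closure of the fraction field of $\mathbb C[[s_1,s_2]]$, with its two commuting derivations $\partial_1,\partial_2$ [Ko]. Its field of constants is $\mathbb C$. A finite system of algebraic differential equations and inequations over $\mathbb K$ that is solvable in a differential field extension is solvable in $\mathbb K$.

Put $\mathcal D=\mathbb K\partial_1+\mathbb K\partial_2$. From now on $d$ denotes the *Kähler* differential $\mathbb K\to\Omega_{\mathbb K/\mathbb C}$. Elements are algebraically independent exactly when their differentials are linearly independent. Linear functionals on $\Omega_{\mathbb K/\mathbb C}$ are the same as $\mathbb C$-derivations of $\mathbb K$.

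Let $\mathcal N\subset\Omega_{\mathbb K/\mathbb C}$ be the annihilator of $\mathcal D$. Lie derivatives make $\mathcal N$ a module over the Noetherian ring of differential operators $\mathbb K[\partial_1,\partial_2]$.

For nonconstant $w\in\mathbb K$, choose $0\neq D\in\mathcal D$ with $Dw=0$, and put $E=E(w)=\ker D$. This is the field of "functions of $w$". It is algebraically closed, carries the derivative $f\mapsto f'$ with respect to $w$, and is closed under primitives and exponentials. Let $\mathcal N_E$ be the $\mathbb K$-span of the forms $df-f'\,dw$ for $f\in E$. We use three facts.

- **(F1)** $\mathcal N_E$ is a nonzero submodule of $\mathcal N$, and $\mathbb K\,dE=\mathbb K\,dw\oplus\mathcal N_E$.
- **(F2)** The elements of $\mathcal N_E$ killed by $D$ form the $E$-span of the forms $df-f'dw$. Every $D$-stable subspace of $\mathcal N_E$ is spanned by such elements.
- **(F3)** If $E\ne\tilde E$, then $\mathcal N_E\cap\mathcal N_{\tilde E}=0$.

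For (F1) and (F2), note that $\mathbb K\,dE=\mathbb K\otimes_E\Omega_{E/\mathbb C}$ and that $D$ acts only on the first factor. A reduced echelon basis of a finite-dimensional stable subspace is therefore killed by $D$, and every stable subspace is a union of such subspaces. For (F3), use $w,\tilde w$ as coordinates. The derivation $\partial/\partial w$ preserves $E$ and has kernel $\tilde E$. Wronskians then show that $E$ and $\tilde E$ are linearly disjoint over $\mathbb C$.

Call a finite indexed family $(E_j)$ of such fields *independent* if the sum of the spaces $\mathcal N_j=\mathcal N_{E_j}$ is direct.

**Theorem 5.1.** *If $(E_j)_{j\in J}$ is a minimal dependent family, there are nonconstant $a_j\in E_j$ with $\sum a_j=0$.*

*Proof.* If $|J|=2$, the fields coincide by (F3) and the assertion is clear. Let $|J|\ge3$. The fields are then distinct.

**A flat relation.** Let $\mathcal R\ne0$ be the kernel of $\bigoplus\mathcal N_j\to\mathcal N$. By minimality, each projection $\mathcal R\to\mathcal N_j$ is injective. Choose $i\ne j$ and commuting $D_i,D_j\in\mathcal D$ with kernels $E_i,E_j$. By (F2), $\mathcal R$ is spanned by elements killed by $D_i$, and also by elements killed by $D_j$.

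Take $0\ne r\in\mathcal R$ with $D_jr=0$. The elements $D_i^nr$ span a finite-dimensional space that is stable under both derivations. Since $\mathbb K$ is differentially closed, this integrable connection has a nonzero horizontal vector. So there are nonzero $\beta_j\in\mathcal N_j$, killed by all Lie derivatives along $\mathcal D$, with $\sum\beta_j=0$. By (F2), $\beta_j\in\Omega_{E_j/\mathbb C}$.

**The forms $\beta_j$ are closed.** Cartan's formula gives $d\beta_j\in\Lambda^2\mathcal N_j$, and we have $\sum d\beta_j=0$. Fix $j$, two further distinct indices $a,b$, and two linear functionals $\phi,\psi$ on $\mathcal N_j$. By minimality, $\phi$ extends to a functional vanishing on $\mathcal N_i$ for $i\ne j,a$. Likewise $\psi$ extends to one vanishing on $\mathcal N_i$ for $i\ne j,b$. Then
$$0=\sum_i d\beta_i(\phi,\psi)=d\beta_j(\phi,\psi).$$
Hence $d\beta_j=0$.

**An algebraic group.** Choose smooth affine varieties $V_j$, with coordinate rings in $E_j$, on which the $\beta_j$ are regular. Choose a smooth affine variety $V$ whose coordinate ring lies in $\mathbb K$ and contains all these rings.

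No $\beta_j$ is exact, because $df\in\mathcal N$ forces $f\in\mathbb C$. By the algebraic de Rham theorem, the map $H^1(\prod V_j,\mathbb C)\to H^1(V,\mathbb C)$ is therefore not injective.

Every smooth variety has a universal morphism to a semi-abelian variety, its quasi-Albanese map. This map induces an isomorphism on $H^1(\,\cdot\,,\mathbb C)$ (Iitaka; see [Fu, §3]). A surjective homomorphism of semi-abelian varieties is injective on $H^1$. So $\mathrm{Alb}(V)\to\prod\mathrm{Alb}(V_j)$ has a nonzero cokernel $Q$. We obtain morphisms $h_j:V_j\to Q$, not all constant, whose sum is constant on $V$.

A nonconstant element of $\mathbb K$ is not killed by $\mathcal D$, and invariant forms span the cotangent spaces of $Q$. So there is an invariant $1$-form $\eta$ on $Q$ for which some $h_j^*\eta$ does not vanish on $\mathcal D$. Taking primitives, choose $a_j\in E_j$ such that $da_j$ and $h_j^*\eta$ agree on $\mathcal D$. The $a_j$ are not all constant. Their sum is constant, and we may take it to be zero.

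Finally put $b_j=\exp a_j\in E_j$. Then $\sum_j(db_j/b_j-da_j)=0$. The $j$th term lies in $\mathcal N_j$, and it is nonzero exactly when $a_j$ is nonconstant. By minimality, every $a_j$ is nonconstant. ∎

## 6. Transcendental mirrors

Use the coordinates $z=X+iY$ and $w=X-iY$, and write lines as $z=\sigma w+m$. For each line of a trajectory,
$$\Omega_{\mathbb K/\mathbb C}=\mathbb K\,d\sigma\oplus\mathbb K\,dm\oplus\mathcal N,$$
and there is a corresponding basis $\partial_\sigma,\partial_m$ of $\mathcal D$.

The *field of a mirror* with reflection point $(z,w)$ is $E=E(w)$. It contains $z$ and $\tau=z'$. Put
$$\alpha=dz-\tau\,dw\in\mathcal N_E,\qquad\alpha'=d\tau-\tau'\,dw\in\mathcal N_E.$$
The mirror is transcendental exactly when $\alpha\ne0$. The form $\alpha'$ is the Lie derivative of $\alpha$ along any $\partial\in\mathcal D$ with $\partial w=1$.

Let $(\sigma,m)$ and $(\tilde\sigma,\tilde m)$ be the incoming and outgoing lines. Neither $\sigma$ nor $\tilde\sigma$ lies in $E$, because both lines are coordinate systems. The reflection law and the differential of the incidence relation are
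$$\sigma\tilde\sigma=\tau^2,\qquad(\sigma-\tau)\,dw=\alpha-w\,d\sigma-dm.\tag{5}$$
The second identity holds equally for the outgoing line.

For an algebraic mirror, each of the two lines is algebraic over the other. For a transcendental mirror, (5) shows that $w$ is transcendental over either line.

Consequently, a derivation that kills one of the two lines also kills the other, provided the mirror is algebraic or the derivation vanishes on $\mathcal N_E$. In the latter case it kills all of $E$. We call this *propagation*.

More generally, let $\delta$ be a derivation killing the outgoing line, and put $f=\alpha(\delta)$. Then (5) gives
$$\delta w=\frac{f\sigma}{\tau(\tau-\sigma)},\qquad\delta\sigma=\frac{2\sigma}{\tau}\big(\alpha'(\delta)+\tau'\delta w\big),\qquad\delta m+w\,\delta\sigma=\frac{f(\sigma+\tau)}{\tau}.\tag{6}$$

**Lemma 6.1.** *Suppose the mirror is transcendental, $0\ne f\in E$, and $\alpha'(\delta)=f'$. Then $1,\delta\sigma,\delta m$ are linearly independent over $\overline{\mathbb C(\sigma,m)}$.*

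*Proof.* Put $h=f/\tau$ and $\mu=z-\tau w$. Then $\tau'\ne0$ and $\mu'=-\tau'w$. The elements $\tau,\mu$ are algebraically independent over $\mathbb C$. Otherwise $w=-\mu'/\tau'$ and $z$ would both be algebraic over $\mathbb C(\tau)$.

By (6), $\delta\sigma$ and $\delta m$ lie in the rational function field $E(\sigma)$. The substitution $m=z-\sigma w$ restricts functions on the dual plane to a generic line in that plane. By Bertini's irreducibility theorem, $\mathbb C(\sigma,m)$ is therefore algebraically closed in $E(\sigma)$. So a linear dependence would give
$$A\,\delta m-B\,\delta\sigma=G,\qquad A,B,G\in\mathbb C[\sigma,m],\quad(A,B)\ne(0,0).$$
View $A,B,G$ in $E[\sigma]$. Their degrees in $\sigma$ then equal their total degrees. With $Q=wA+B$, formula (6) becomes
$$Ah(\sigma+\tau)-2\sigma Q\Big(h'+\frac{h\tau'}{\tau-\sigma}\Big)=G.\tag{7}$$

There can be no pole at $\sigma=\tau$, so $Q(\tau)=wA(\tau,\mu)+B(\tau,\mu)=0$. Differentiating with respect to $w$ gives $A(\tau,\mu)+\tau'Q_\sigma(\tau)=0$. Setting $\sigma=\tau$ in (7) now gives $G(\tau,\mu)=0$. Hence $G=0$.

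We may therefore take $A,B$ coprime. They remain coprime in $E[\sigma]$, since a generic line avoids their common zeros. Equation (7) reads
$$Ah(\sigma+\tau)(\tau-\sigma)=2\sigma Q\,\big(h'(\tau-\sigma)+h\tau'\big).\tag{8}$$
Thus $A$ and $Q$ are nonzero and coprime, $Q$ divides $\sigma^2-\tau^2$, and $Q(\tau)=0$. Also $\sigma$ divides $A$, and $\deg A,\deg B\le\deg Q$.

*Suppose $\deg Q=2$.* Write
$$A=\sigma(p_0+p_1\sigma+p_2m),\qquad B=b_0+b_1\sigma+b_2m+b_3\sigma^2+b_4\sigma m+b_5m^2.$$
The coefficient of $\sigma$ in $Q$ must vanish. It equals $b_1+(p_0-b_2)w+b_4z+(p_2-2b_5)zw$, so all four of its coefficients vanish. The nonconstant rational function
$$\Phi=(b_0+b_2m+b_5m^2+p_1\sigma m-b_3\sigma^2)/\sigma$$
then satisfies $\sigma^2\Phi_m=A$ and $\sigma^2\Phi_\sigma=-B$. Hence $\Phi(\tau,\mu)'=-\tau'Q(\tau)/\tau^2=0$. This contradicts the independence of $\tau,\mu$.

*Suppose $\deg Q=1$.* After scaling, $A=\sigma$ and $B=b_0+b_1\sigma+b_2m$. Then $Q=c(\sigma-\tau)$, where
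$$c=(1-b_2)w+b_1,\qquad c\tau+b_0+b_2z=0.\tag{9}$$
Comparing coefficients in (8) gives $h'/h=1/(2c)$ and $\tau'/\tau=-1/c$. So $f'/f=-1/(2c)$.

On the other hand, applying $d$ to (9) gives $c\alpha'+b_2\alpha=0$, so $cf'+b_2f=0$. Hence $b_2=\frac12$. Now (9) says that $(w+2b_1)(z+2b_0)$ is constant. This contradicts transcendence. ∎

Call two transcendental mirrors *consecutive* if only algebraic mirrors lie between them.

**Lemma 6.2.** *Consecutive transcendental mirrors have different fields.*

*Proof.* Let their reflection points be $(z_0,w_0)$ and $(z_1,w_1)$. Let $(\sigma,m)$ be the line leaving the first, and $(\hat\sigma,\hat m)$ the line arriving at the second. Then $\hat\sigma,\hat m\in F=\overline{\mathbb C(\sigma,m)}$.

By (5), $D=\partial_\sigma-w_0\partial_m$ kills $w_0$. If the fields agree, it also kills $w_1$, and (5) gives
$$D\hat m+w_1D\hat\sigma=0.\tag{10}$$
Applying $D$ and eliminating $w_1$ gives $D\hat\sigma\,D^2\hat m=D\hat m\,D^2\hat\sigma$. This is a polynomial equation for $w_0$ over $F$. Since $w_0$ is transcendental over $F$, it holds with $w_0$ replaced by any complex number.

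So a locally biholomorphic branch of the algebraic map $(\sigma,m)\mapsto(\hat\sigma,\hat m)$ takes straight lines to straight lines. By the local fundamental theorem of projective geometry, it is projective, and hence rational. By Corollary 4.2 there is no mirror between the two. Then (10) gives $w_1=w_0$, so the two reflection points coincide. This is a contradiction. ∎

**Proposition 6.3.** *The fields of the transcendental mirrors of a trajectory form an independent family.*

*Proof.* Otherwise choose a shortest dependent run $E_0,\dots,E_n$ of fields of consecutive transcendental mirrors. By Lemma 6.2 and (F3), $n\ge2$. A minimal dependent subfamily contains the indices $0$ and $n$. Theorem 5.1 gives
$$a_0+a_1+\dots+a_n=0,\qquad a_j\in E_j,\quad a_0\text{ nonconstant}.$$
Put $\varepsilon_j=da_j-a_j'\,dw_j$.

**A derivation.** Let $\mathcal M$ be the submodule of $\mathcal N/(\mathcal N_2+\dots+\mathcal N_n)$ generated by $\alpha_0,\varepsilon_0,\alpha_1,\varepsilon_1$. Since $E_1,\dots,E_n$ are independent, $\alpha_1\ne0$ in $\mathcal M$.

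Module homomorphisms $\mathcal M\to\mathbb K$ are the solutions of a finite linear differential system. This system has a solution with $\alpha_1\ne0$ in the fraction field of $\mathrm{Sym}_{\mathbb K}\mathcal M$. It therefore has one in $\mathbb K$.

Extend this solution linearly to a derivation $\delta$ that vanishes on $\mathcal N_2,\dots,\mathcal N_n$ and kills the line leaving mirror $1$. Because $\delta$ is a module homomorphism on $\mathcal M$,
$$\alpha_j(\delta),\ \varepsilon_j(\delta)\in E_j\quad(j=0,1),\qquad\alpha_1'(\delta)=\alpha_1(\delta)'.$$
So Lemma 6.1 applies at mirror $1$. By propagation, $\delta$ kills $a_2,\dots,a_n$. Hence it kills $a_0+a_1$.

**Separation of variables.** Let $(\sigma,m)$ be the line arriving at mirror $1$, and put $F=\overline{\mathbb C(\sigma,m)}$. The line leaving mirror $0$ is defined over $F$. By (5), for $j=0,1$ the differentials of $E_j$ span $\mathcal N_j$ modulo $d\sigma,dm$. Since $\mathcal N_0\cap\mathcal N_1=0$, the fields $E_0F$ and $E_1F$ are algebraically independent over $F$. As $F$ is algebraically closed, they are linearly disjoint over $F$.

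Put $D=(\delta\sigma)\partial_\sigma+(\delta m)\partial_m$. Then
$$0=(\delta-D)a_0+\delta a_1+(\partial_\sigma a_0)\,\delta\sigma+(\partial_ma_0)\,\delta m.\tag{11}$$
The derivation $\delta-D$ kills $F$ and agrees with $\delta$ on $\mathcal N$. So by (5), the elements $(\delta-D)a_0$, $\partial_\sigma a_0$ and $\partial_ma_0$ lie in $E_0F$. By (6), the elements $\delta a_1$, $\delta\sigma$ and $\delta m$ lie in $E_1F$.

In the tensor product of quotient vector spaces $(E_0F/F)\otimes_F(E_1F/F)$, equation (11) becomes
$$\partial_\sigma a_0\otimes\delta\sigma+\partial_ma_0\otimes\delta m=0.$$
By Lemma 6.1, $\delta\sigma$ and $\delta m$ are linearly independent modulo $F$. Hence $\partial_\sigma a_0$ and $\partial_ma_0$ lie in $F$.

The partial derivatives of $a_0$ in the coordinates of the line leaving mirror $0$ then also lie in $F$. By (5), and since $a_0'\ne0$, their ratio is $w_0$. So $w_0\in F$, contradicting the transcendence of mirror $0$. ∎

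**Proof of Theorem 2.** By Corollary 4.2, we may assume that there is a transcendental mirror. Consider the first one. By Proposition 6.3, there is a derivation $\delta$ such that

- $\delta$ kills $\ell_k$;
- $\delta$ vanishes on $\mathcal N_E$ for every later transcendental mirror;
- $f=\alpha(\delta)\ne0$ at the first one.

By propagation, $\delta$ kills the line leaving the first transcendental mirror.

Suppose $\ell_k$ is defined over $\mathbb C(\ell_0)$. Both lines are generic, so $\ell_0$ is algebraic over $\mathbb C(\ell_k)$ and is killed by $\delta$. By propagation, so is the line $(\sigma,m)$ arriving at the first transcendental mirror. But (6) gives
$$\delta m+w\,\delta\sigma=f(\sigma+\tau)/\tau\ne0.$$
This contradiction proves Theorem 2, and with it Theorem 1 and the Corollary. ∎
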